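\documentclass[12pt]{article}
\usepackage{amsmath, amsthm, amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\p}{\mathfrak p}
\newcommand{\n}{\mathfrak n}
\newcommand{\s}{\mathfrak s}
\newcommand{\z}{\mathfrak z}
\newcommand{\fa}{\mathfrak a}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}

\title{Equality in Brooks' bound for covers with positive spectrum and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The bottom of the spectrum of a regular cover of a closed manifold is at most one quarter of the square of its volume entropy. We determine the case of equality for all real analytic metrics with positive spectrum, with no assumption on the curvature, the topology or the deck group. Equality forces the cover to map harmonically to a symmetric space of noncompact type, by a map which is horizontally conformal on each irreducible factor. The deck group is then an extension of a cocompact lattice with amenable kernel.

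As an application, equality characterizes the locally symmetric spaces among closed aspherical analytic manifolds whose fundamental group has trivial amenable radical and is not virtually a product.
\end{abstract}

\section{Introduction}

Let $M$ be a connected regular Riemannian cover of a closed manifold, with deck group $\Gamma$. Denote by $\lambda_1(M)$ the bottom of the $L^2$ spectrum of the Laplacian and by
\[
v(M)=\lim_{R\to\infty}\frac1R\log \mathrm{vol}\,B_o(R)
\]
the volume entropy. By a theorem of Brooks \cite{B},
\begin{equation}\label{eq-brooks}
\lambda_1(M)\le \frac{v(M)^2}{4},
\end{equation}
with equality on symmetric spaces of noncompact type. We ask on which other manifolds equality can hold.

The two sides of (\ref{eq-brooks}) compete in much of the analysis on manifolds with positive spectrum. Li and Wang \cite{LiW} showed that the square integral of Green's function over a unit annulus of radius $R$ is $O(e^{-2\sqrt{\lambda_1}R})$. This decay does not in general compensate for the growth of the volume, which is the obstacle that Munteanu and Sesum \cite{MS} had to overcome in solving the Poisson equation. Equality in (\ref{eq-brooks}) means that the two rates agree. It also means that the Poisson equation $\Delta u=1$ has a solution with $|\nabla u|\le 1/v(M)$, the smallest bound which the volume growth allows.

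The known rigidity results assume control of the geometry. For universal covers of negatively curved manifolds, Ledrappier \cite{L1} proved that equality forces the horospheres to have constant mean curvature. The metric is then symmetric by Foulon and Labourie \cite{FL}, Benoist, Foulon and Labourie \cite{BFL}, and Besson, Courtois and Gallot \cite{BCG}. Ledrappier and Shu \cite{LS} extended this to manifolds without focal points, using work of A.~Zimmer \cite{AZ}, who also treated visibility manifolds without conjugate points. Wang \cite{W} and Ledrappier and Wang \cite{LW} proved rigidity when $\lambda_1$ or $v$ has the largest value permitted by a lower Ricci bound. For a general cover, Ledrappier \cite{L2} showed that equality produces horofunctions of constant Laplacian. Our main result classifies the equality case for every cover with an analytic metric.

\begin{theorem}\label{thm-main}
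Let $M$ be a regular cover of a closed real analytic Riemannian manifold, with deck group $\Gamma$ and $v(M)>0$. Then $\lambda_1(M)=v(M)^2/4$ if and only if there are a symmetric space of noncompact type $X=X_1\times\dots\times X_k$, with irreducible factors $X_i$, and a harmonic map $\pi:M\to X$ such that
\begin{equation}\label{eq-dil}
d\pi\circ d\pi^*=\bigoplus_i\alpha_i\,\mathrm{Id}_{TX_i},\qquad \sum_i\alpha_i\,v(X_i)^2=v(M)^2
\end{equation}
for some functions $\alpha_i\ge0$ on $M$. In this case $X$ and $\pi$ can be chosen so that:
\begin{enumerate}
\item[(a)] $\pi$ is equivariant for a homomorphism of $\Gamma$ onto a cocompact lattice in $\mathrm{Isom}(X)$, and the kernel is amenable;
\item[(b)] $\pi$ is a submersion on a dense open set, and every bounded harmonic function on $M$ is the pull back of one on $X$.
\end{enumerate}
\end{theorem}

If $X$ is irreducible, the conditions on $\pi$ say that, after scaling $X$, it is a Riemannian submersion with minimal fibers and $v(X)=v(M)$. Fibers do occur, as the products of $X$ with closed manifolds or Euclidean spaces show. We give two applications. In the first the topology excludes fibers.

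\begin{theorem}\label{thm-asph}
Let $M$ be the universal cover of a closed aspherical real analytic Riemannian manifold. Assume that $\Gamma$ has no nontrivial amenable normal subgroup and is not virtually a product of two infinite groups. Then $\lambda_1(M)=v(M)^2/4$ if and only if $M$ is a symmetric space of noncompact type.
\end{theorem}

The second concerns the Poisson equation and three other classical inequalities. Write $\mathrm{Ch}$ for the Cheeger constant of $M$, and $\ell$ and $\beta$ for the linear drift and the Kaimanovich entropy of the diffusion generated by $\Delta$.

\begin{theorem}\label{thm-gap}
Let $M$ be as in Theorem \ref{thm-main} and $v=v(M)$. Suppose that the quotient of $\Gamma$ by its amenable radical is not a cocompact lattice in the isometry group of a symmetric space of noncompact type. Then
\[
4\lambda_1(M)<v^2,\qquad \mathrm{Ch}<v,\qquad \ell<v,\qquad \beta<v^2,
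\]
and every solution of $\Delta u=1$ has $\sup|\nabla u|>1/v$.
\end{theorem}

The proof uses analyticity in an essential way, and we do not settle the case of metrics which are only smooth.

Several ideas come from earlier work. Regularity is extracted from the Riccati equation in the spirit of \cite{FL}. We produce a Lie algebra from recurrence following Gromov \cite{G} and \cite{BFL}, although here no Anosov property and no boundary sphere are available. The comparison with the symmetric space is related to the barycenter method of \cite{BCG} and to the circumcenters of Biswas \cite{Bi}. Analytic dependence of Busemann functions, with an argument close to Lemma \ref{lem-analytic}, also appears in Wan's recent proof that closed harmonic manifolds are locally symmetric \cite{Wan}.

Section \ref{sect-prel} collects the tools. Theorem \ref{thm-main} is proved in section \ref{sect-main}, and Theorems \ref{thm-asph} and \ref{thm-gap} are deduced from it in section \ref{sect-appl}.

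\section{Preliminaries}\label{sect-prel}

In this section and the next the metric is analytic and, unless stated otherwise, $v(M)=1$ and $\lambda_1(M)=1/4$. We fix $o\in M$ and write $dx$ for the volume, normalized to give $M/\Gamma$ mass one.

\bigskip
\textbf{Ground states}

The form $\cQ(f)=\int(|\nabla f|^2-f^2/4)$ is nonnegative. For $t>1$ let $\chi_t$ be the positive multiple of $e^{-td(o,\cdot)/2}$ of $L^2$ norm one. If $w>0$ and $\Delta w=-w/4$, integration by parts gives
\begin{equation}\label{eq-ground}
\int|\nabla\chi_t-\chi_t\nabla\log w|^2=\cQ(\chi_t)=\frac{t^2-1}4\longrightarrow0\qquad(t\downarrow1).
\end{equation}

\bigskip
\textbf{The Poisson boundary}

Let $\cH$ be the set of solutions on $M$ of
\begin{equation}\label{eq-b}
|\nabla b|=1,\qquad \Delta b=1,
\end{equation}
taken modulo constants and normalized by $b(o)=0$. It is a compact $\Gamma$-space of analytic functions, and $\Delta e^{sb}=s(1+s)e^{sb}$ for $b\in\cH$. Put $\Omega=(M\times\cH)/\Gamma$.

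A positive harmonic function is the integral of the minimal ones $k$, $k(o)=1$, against a unique measure, its Martin measure. The Martin measure $\mu$ of the constant $1$ is the Poisson boundary. By \cite{K1} and \cite{L2},
\begin{equation}\label{eq-kaim}
\int_{M/\Gamma}\int\frac{|\nabla k|^2}{k}\,d\mu\,dx=\beta\le v(M)^2=1.
\end{equation}
Part (a) of the next lemma is essentially contained in \cite{L2}.

\begin{lemma}\label{lem-bdry}
(a) There is a unique measure $\nu$ on $\cH$ with $\int e^{-b}d\nu\equiv1$, and $b\mapsto e^{-b}$ takes it to $\mu$. In particular the measures $\nu_x=e^{-b(x)}\nu$ are $\Gamma$-equivariant.

(b) If the Martin measure of $\int e^{-b}d\nu'$ is absolutely continuous with respect to $\mu$, then $\nu'\ll\nu$.

(c) Every nonempty closed invariant subset of $\cH$ has full measure.
\end{lemma}

\begin{proof}
Following Patterson \cite{P}, let $\nu_t$ be the probability measure giving the function $d(\cdot,\gamma o)-d(o,\gamma o)$ a weight proportional to $e^{-td(o,\gamma o)}$. For a test function $f$, the Cauchy--Schwarz inequality for $\cQ$ gives $\sum_\gamma\cQ(\chi_t,f\circ\gamma)^2\le C_f\cQ(\chi_t)$. Hence
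\[
\int\Big(\int e^{-tb/2}(\Delta f+f/4)\,dx\Big)^2d\nu_t(b)\longrightarrow0.
\]
A limit $\nu$ is therefore carried by $1$-Lipschitz functions with $\Delta e^{-b/2}=-e^{-b/2}/4$. These satisfy $2\Delta e^{-b}=(|\nabla b|^2-1)e^{-b}\le0$. The function $\int e^{-b}d\nu$ is $\Gamma$-invariant and superharmonic, so it is constant and $\nu$ is carried by $\cH$.

Now let $\nu$ be any measure as in (a), and let $\mu_b$ be the Martin measure of $e^{-b}$, so that $\mu=\int\mu_b\,d\nu$. Jensen's inequality gives $\int k^{-1}|\nabla k|^2d\mu_b\ge e^{-b}$, and (\ref{eq-kaim}) forces equality. Thus $\mu_b$ is the point mass at $e^{-b}$ for almost every $b$, which proves (a).

In (b), $\mu_b$ is carried by $\{e^{-b'}:b'\in\cH\}$ for $\nu'$-almost every $b$. Then the unit vector $\nabla b$ is an average of the unit vectors $\nabla b'$, so again $\mu_b$ is a point mass.

For (c), take $b$ in the set and push $\chi_t^2dx$ to $\Omega$ by $x\mapsto(x,b)$. By (\ref{eq-ground}) with $w=e^{-b/2}$, a limit lifts to an invariant measure $e^{-b'(x)}dx\,d\nu'(b')$. The invariant harmonic function $\int e^{-b'}d\nu'$ equals $1$, so $\nu'=\nu$.
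\end{proof}

The probability measure $m=dx\,d\nu_x$ on $\Omega$ is invariant under the flow moving $x$ along $-\nabla b$, since $e^{-b}\nabla b$ is divergence free. The map $(x,b)\mapsto-\nabla b(x)$ takes this flow to the geodesic flow. We call a point typical if it lies in a suitable set of full measure.

\bigskip
\textbf{Cocycles}

Our linear cocycles over this flow are bounded in bounded time. We use the following standard consequences of the theorems of Birkhoff and Oseledets and of recurrence, compare \cite{Wo}. If a cocycle strictly increases (decreases) a measurable norm, its Lyapunov exponents are positive (negative). If the exponents are all positive or all negative, every invariant measurable linear or quadratic form vanishes. A measurable function which is monotone along orbits is constant on almost every orbit.

\bigskip
\textbf{Analytic hulls and analytic families}

A $\sigma$-finite measure on an analytic manifold splits into countably many pieces, each carried by a connected analytic submanifold $\Sigma$ and giving no mass to analytic submanifolds of smaller dimension. This follows by exhaustion, starting in dimension zero. The germ of $\Sigma$ is well defined at almost every point, and we call it the \emph{hull}. An analytic function vanishing on a subset of positive measure of a piece vanishes on $\Sigma$. By the constant rank theorem, an analytic map sends the hull submersively onto the hull of the image measure at almost every point.

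\begin{lemma}\label{lem-analytic}
Let $u\mapsto K_u$ be a continuous map from an analytic manifold to the harmonic functions on $M$. If $K_u(x)$ is analytic in $(x,u)$ for $x$ in some ball, then it is so for all $x$.
\end{lemma}

\begin{proof}
Expand $K_u$ in Chebyshev polynomials on a small cube. The coefficients are harmonic functions which are uniformly bounded on each compact set and decay geometrically on a small ball. By the three balls inequality they decay geometrically on each compact set.
\end{proof}

\section{The case of equality}\label{sect-main}

We prove Theorem \ref{thm-main} by identifying the Poisson boundary. The steps are the following.

\begin{enumerate}
\item[(i)] The law of $\nabla b(x)$ under $\nu_x$ is symmetric, so a typical flow line is also a flow line of an opposite solution $b^-$.
\item[(ii)] The measure $\nu$ lives on finite dimensional analytic families. The relation of being opposite gives these a geometric structure.
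\item[(iii)] The symmetries of this structure form a semisimple Lie algebra, and $\nu$ is carried by a single flag manifold.
\item[(iv)] This is the full flag manifold of a symmetric space $X$, and each $\nu_x$ is the harmonic measure of a point $\pi(x)\in X$.
\end{enumerate}

\subsection{Opposite solutions}

\begin{proposition}\label{prop-flip}
For each $s>0$ there is a measure $\kappa_s$ on $\cH\times\cH$ such that, for every $x$, both marginals of $\kappa_{s,x}=e^{-(1+s)(b+b')(x)}\kappa_s$ equal $\nu_x$. Moreover
\begin{equation}\label{eq-opp}
\int|\nabla b+\nabla b'|^2(x)\,d\kappa_{s,x}=\frac2{1+s}.
\end{equation}
Consequently the law of $\nabla b(x)$ under $\nu_x$ is invariant under $\xi\mapsto-\xi$.
\end{proposition}

\begin{proof}
Put $\lambda=s(1+s)$ and $\Phi(x,y)=\int e^{sb(y)-(1+s)b(x)}d\nu(b)$. Then $\Delta_x\Phi=\Delta_y\Phi=\lambda\Phi$, $\Phi(x,x)=1$ and $|\nabla_y\log\Phi|\le s$. If $p=p_t(x,y)$ is the heat kernel, $\mu_t=e^{-\lambda t}p\,\Phi\,dx\,dy$ is a probability measure on $(M\times M)/\Gamma$. Set
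\[
P(t)=\int|\nabla_x\log p|^2d\mu_t,\qquad R(t)=\int|\nabla_x\log\Phi|^2d\mu_t.
\]
Integration by parts in $x$, justified by the Gaussian and gradient bounds for $p$, gives
\begin{gather*}
\frac d{dt}\int\log p\,d\mu_t=-P,\qquad \frac d{dt}\int\log\Phi\,d\mu_t=\lambda+R,\\
\int\langle\nabla_x\log p,\nabla_x\log\Phi\rangle\,d\mu_t=-\lambda,\qquad
\frac d{dt}\int d(x,y)\,d\mu_t\le(P+R+2\lambda)^{1/2}.
\end{gather*}
The second identity can equally be derived in the variable $y$. Hence $R=\int|\nabla_y\log\Phi|^2d\mu_t\le s^2$.

The entropy $-\int\log(e^{-\lambda t}p\,\Phi)\,d\mu_t$ has derivative $P-R$. Since $v(M)=1$, it is at most $(1+\varepsilon)\int d(x,y)\,d\mu_t+C_\varepsilon$. So the average $\bar P$ of $P$ over $[1,T]$ satisfies
\[
\bar P-s^2\le(1+\varepsilon)(\bar P+s^2+2\lambda)^{1/2}+o(1),
\]
and $\limsup\bar P\le(1+s)^2$. Therefore the average over $[1,T]$ of
\begin{equation}\label{eq-defect}
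\int|s\nabla_x\log p+(1+s)\nabla_x\log\Phi|^2d\mu_t=s^2P+(1+s)^2R-2\lambda^2
\end{equation}
tends to zero.

Assign to $y$ the function $b=s^{-1}\log(\Phi(\cdot,y)/\Phi(o,y))$. It lies in the compact set of normalized solutions of $\Delta b+s|\nabla b|^2=1+s$. Push the measure
\[
e^{-\lambda t}p_t(x,y)\,e^{sb'(y)-(1+s)b'(x)}dx\,dy\,d\nu(b')
\]
to the variables $(x,b,b')$, average over $[1,T]$, and take a weak limit. By (\ref{eq-defect}) the limit has logarithmic derivative $-(1+s)(\nabla b+\nabla b')$ in $x$, so it has the form $dx\,d\kappa_{s,x}$. Its marginal in $(x,b')$ is $m$. Its marginal in $(x,b)$ has logarithmic derivative $-\nabla b$, so it equals $e^{-b}dx\,d\nu'$ for some $\nu'$.

For a test function $f(x,b)$ we have $\frac d{dt}\int f\,d\mu_t=\int(\Delta f+2s\langle\nabla b,\nabla f\rangle)\,d\mu_t$. In the limit the right side vanishes, that is, $\int\langle\nabla b,\nabla f\rangle e^{-b}dx\,d\nu'=0$. Thus $\Delta b=|\nabla b|^2$, and so $b\in\cH$, for $\nu'$-almost every $b$. Lemma \ref{lem-bdry} gives $\nu'=\nu$.

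Finally, differentiate in $x$ the identity for the first marginal and pair it with $\nabla b$. This gives $(1+s)\int(1+\langle\nabla b,\nabla b'\rangle)\,d\kappa_{s,x}=1$, which is (\ref{eq-opp}). Letting $s\to\infty$ yields the symmetry.
\end{proof}

\subsection{Finite dimensional families}

Push $m$ to the bundle $J^k$ of $k$-jets of functions modulo constants, and let $\Sigma_k$ be the hull at the jet of a typical $(x,b)$. By Fubini's theorem and analyticity, $\Sigma_k$ contains the jets of $b$ at all points near $x$. The geodesic flow acts analytically on jets of solutions of $|\nabla b|=1$, so it preserves these hulls. We regard $\Sigma_1$ as a submanifold of the unit tangent bundle by means of $-\nabla b$.

\begin{lemma}\label{lem-finite}
For typical $(x,b)$ and large $k$, the hull $\Sigma_k$ is foliated by the jets of an analytic family $b_\theta$, $\theta\in\Theta$, of solutions of (\ref{eq-b}) near $x$.
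\end{lemma}

\begin{proof}
Let $g_k\subset\mathrm{Sym}^kT_x^*M$ be the kernel of $T\Sigma_k\to TJ^{k-1}$. The total derivatives of the equations of $\Sigma_k$ vanish on $\Sigma_{k+1}$. So $g_{k+1}$ lies in the space $g_k^{(1)}$ of polynomials whose first derivatives belong to $g_k$. In other words, the annihilators of the $g_k$ form a graded ideal. By Hilbert's basis theorem $g_{k+1}=g_k^{(1)}$ for large $k$. At a typical point this equality persists nearby, so the fibers of $\Sigma_{k+1}\to\Sigma_k$ are open subsets of affine spaces.

On the other hand, apply $\Delta^k$ to $|\nabla b|^2=1$, commute derivatives and use $\Delta b=1$. By induction one obtains an equation $|\nabla^{k+1}b|^2=A$, where $A$ is affine in $\nabla^{k+1}b$ with coefficients depending analytically on the $k$-jet. The fibers therefore lie on spheres, so they are points. Now $\Sigma_{k+1}$ defines an analytic plane field along $\Sigma_k$. It has an integral manifold in $\Sigma_k$ through almost every point, so it is tangent to $\Sigma_k$ and integrable.
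\end{proof}

By a chart we mean a small convex ball $D$, such a family on $D$, and a compact set $B_0\subset\cH$ of functions whose restrictions belong to the family, with $\Theta$ the hull of $\nu|_{B_0}$. Countably many charts cover almost all of $M\times\cH$.

Let $T$ be the space of variations $\varphi=\partial_\theta b_\theta$ modulo constants. They satisfy $\langle\nabla b,\nabla\varphi\rangle=0$, and the flow acts on $T$ by extending $\varphi$ as a constant along flow lines. The space
\[
N=\{\nabla\varphi(x):\varphi\in T\}
\]
is the vertical tangent space of $\Sigma_1$. Write $U=\Hess b$ and use a prime for the covariant derivative along the flow. The induced cocycle on $N$ is $\zeta'=U\zeta$.

\begin{lemma}\label{lem-exp}
The cocycle on $N$ has no negative exponent. At typical points, $\int_0^\infty|\zeta_t|^2dt=\infty$ for every nonzero $\zeta\in N$.
\end{lemma}

\begin{proof}
First let $b$ be typical in two charts, over $D$ and $D_1$. Solving $|\nabla b_\theta|=1$ along one flow line from $D$ to $D_1$ continues the first family to the second. Continuations along different lines agree on the solutions common to both charts, hence on the hull. So a variation $\varphi$ on $D$, transported along all flow lines which reach $D_1$, agrees there with a single variation of the second family.

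Suppose there is a negative exponent on a set of positive measure. We lift an Oseledets vector to $T$ and use Birkhoff's theorem and Egorov's theorem. This gives a chart, numbers $0<\varepsilon<a$, and a set $A\subset D\times B_0$ of positive measure with the following properties. Each $(x,b)\in A$ has a variation $\varphi$ with $|\nabla\varphi|\ge c$ and $\|\varphi\|_{C^2}\le C$ on $D$. For all $t\ge t_0$, its flow line meets some translate $\gamma D$ at a time in $[t,(1+\varepsilon)t]$, with $b\in\gamma B_0$, and the transported $\varphi$ oscillates by at most $e^{-at}$ on $\gamma D$.

Fix $b$. By the first paragraph, the points of $D$ whose flow lines meet this $\gamma D$ lie in $\{|\varphi-\varphi(x)|\le e^{-at}\}$, a set of volume at most $Ce^{-at}$. For a set of $b$ of positive measure, at least $ce^{at}$ translates must therefore occur, and $e^{-b}\ge ce^t$ on each of them. With $R=(1+\varepsilon)t+C$ we get
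\[
\int_{B_o(R)}dx=\int\int_{B_o(R)}e^{-b}dx\,d\nu\ge ce^{(1+a)t},
\]
contrary to $v(M)=1$.

The vectors with $\int_0^\infty|\zeta_t|^2dt<\infty$ form an invariant subbundle on which this integral defines a strictly decreasing norm. That subbundle has negative exponents, so it is zero.
\end{proof}

\begin{lemma}\label{lem-unique}
Let $(x,b)$ be typical, and let $b_1$ solve (\ref{eq-b}) near $x$. If $\nabla b_1(x)=\nabla b(x)$ and the graph of $-\nabla b_1$ lies in $\Sigma_1$, then $\Hess b_1(x)=\Hess b(x)$.
\end{lemma}

\begin{proof}
The image $V$ of $W_0=\Hess(b_1-b)(x)$ lies in $N$. Let $Y'=UY$, $Y_0=I$, and $G_t=\int_0^tY^*Y$. Both Hessians solve the Riccati equation $U'=U^2+\mathcal R$, where $\mathcal R$ is the Jacobi operator. Their difference is therefore $YW_0(I-G_tW_0)^{-1}Y^*$, with trace $-(\log\det(I-G_tW_0))'$. This trace vanishes for small $t$. By analyticity $\det(I-G_tW_0)=1$ for all $t$, so the determinant of the form $W_0^{-1}-G_t$ on $V$ is constant. By Lemma \ref{lem-exp} all eigenvalues of $G_t|_V$ tend to infinity. Hence $V=0$.
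\end{proof}

It follows that $g_k=0$ for all $k\ge2$, so $\Sigma=\Sigma_1$ is itself foliated by the graphs of $-\nabla b_\theta$, and $T\cong N$. A typical $b$ is determined by the vector $\nabla b(x)$. Moreover, almost all solutions which contribute to the piece of the measure on $\Sigma$ are leaves of this one foliation.

By Proposition \ref{prop-flip} the same statements hold with the sign reversed. So near a typical point $q=(x_0,b)$ the manifold $\Sigma$ has two analytic foliations $\cF^+$ and $\cF^-$, by graphs of $-\nabla b_\theta^+$, $\theta\in\Theta^+$, and of $\nabla b^-_\eta$, $\eta\in\Theta^-$. The measure has conditional densities $e^{-b^\pm}dx$ along their leaves. Define the local diffeomorphisms $\sigma_x:\Theta^+\to\Theta^-$ by
\begin{equation}\label{eq-sigma}
\nabla b^-_{\sigma_x\theta}(x)=-\nabla b^+_\theta(x).
\end{equation}
We identify both $T\Theta^\pm$ with $N$. Put $U^\pm=\Hess b^\pm$, $S=U^++U^-$ and $E=\mathrm{im}\,S\subset N$. Note that $\tr S=2$, so $E\ne0$.

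\begin{lemma}\label{lem-S}
The form $h(\zeta)=\langle S^{-1}\zeta,\zeta\rangle$ on $E$ is positive definite. The exponents are positive on $E\subset T\Theta^+$, negative on $E\subset T\Theta^-$, and zero on $N/E$.
\end{lemma}

\begin{proof}
The cocycles on $T\Theta^\pm$ are $\zeta'=\pm U^\pm\zeta$. The Riccati equations give
\[
S'=U^+S-SU^-=SU^+-U^-S,
\]
so both cocycles preserve $E$. They agree on $N/E$. By Lemma \ref{lem-exp} the first has nonnegative exponents and the second nonpositive ones, so the exponents on $N/E$ vanish. Along the first cocycle $h(\zeta)'=|\zeta|^2$. By Lemma \ref{lem-exp}, $h$ becomes positive definite for large $t$, and its signature is constant. Thus $h$ defines a strictly increasing norm. The other cocycle is treated in the same way.
\end{proof}

\subsection{The incidence structure}

Near $q$, the vector fields tangent to $\cF^\pm$ generate under brackets a distribution of constant rank. We call its local leaves plaques. Each generating field has an analytic divergence with respect to our measure on $\Sigma$, and hence so does every analytic field tangent to the plaques. In a flow box the measure is therefore a positive analytic function times the product of Lebesgue measure on the plaques with a transverse measure.

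In particular a typical plaque lies in the support. Its leaf spaces $L^\pm\subset\Theta^\pm$ thus consist of restrictions of elements of $\cH$. They carry analytic densities $\mathrm{vol}^\pm$, unique up to a common factor, such that $K^\pm(x,\cdot)=e^{-b^\pm(x)}\mathrm{vol}^\pm$ satisfy
\begin{equation}\label{eq-meas}
\sigma_x^*K^-(x,\cdot)=K^+(x,\cdot)
\end{equation}
for $x$ near $x_0$. By Lemma \ref{lem-analytic}, $K^\pm$ is analytic on $M\times L^\pm$.

The image of the plaque in $L^+\times L^-$ is a submanifold $I$. The tangent bundle $TI$ contains $E^+=E\oplus0$ and $E^-=0\oplus E$, which are integrable and together bracket generating. The fiber $Z$ over $(\theta,\eta)\in I$ consists of critical points of $b_\theta^++b_\eta^-$ and is tangent to $\ker S$. Hence
\begin{equation}\label{eq-varpi}
\varpi(\theta,\eta)=K^+(x,\theta)K^-(x,\eta),\qquad x\in Z,
\end{equation}
is a well defined section along $I$ of the density bundle of $L^+\times L^-$. The germ of $(L^+,L^-,I,\mathbb R_+\varpi)$ will be called the \emph{structure} at $q$. The flow and $\Gamma$ induce isomorphisms of structures which respect $K^\pm$ up to a constant.

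For $x\in Z$, the function $\log\big(\varpi/(K^+(x,\cdot)K^-(x,\cdot))\big)$ on $I$ is $b^++b^-$ at $x$ minus its critical value. It has a critical point at $(\theta,\eta)$, with Hessian $(\zeta^+,\zeta^-)\mapsto h(\zeta^++\zeta^-)$. Denote the blocks of this Hessian on $E^+\oplus E^-$ by $h^+$, $h^-$ and $\omega$. In fixed bases of $E^\pm$,
\begin{equation}\label{eq-dets}
(\det\omega)^2=\det h^+\det h^->0.
\end{equation}
In coordinates, the covector $d_\theta\log K^+(x,\cdot)$ has a restriction to $E^+$ which is independent of $x\in Z$. It ranges over an open subset of the affine space $\cA$ of all covectors with this restriction. The mixed block $\omega$ involves only first derivatives of $K^+$, and it is an affine function on $\cA$.

\begin{lemma}\label{lem-det}
The polynomial $\det\omega$ is a nonzero constant on $\cA$.
\end{lemma}

\begin{proof}
Choose coordinates $(u,\delta)$ on $\Theta^-$ and $(y,w)$ near $x_0$ such that $\sigma_x\theta=(y,0)$ and $Z=\{y=0\}$. Here $u,y\in\mathbb R^r$, $r=\dim E$. As a function of $y$, $f=b^+_\theta+b^-_{(u,\delta)}$ has a nondegenerate minimum, located at $y=u$ when $\delta=0$. The minimum value has the form
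\[
f_0(u,\delta)+\delta\cdot z(w,u,\delta),\qquad z(0,u,\delta)=0.
\]
Since $z(w,u,0)$ is the increment of $\partial_\delta b^-$ along the fiber, $z$ is a submersion in $w$.

Disintegrate $\kappa_s$ over its first variable. At $b=b^+_\theta$ we obtain a measure $\kappa_s^b$ with $\int e^{-(1+s)(b+b')}d\kappa_s^b(b')=e^{-b}$. Keep only those $b'$ which belong to a small box in $\Theta^-$. The integral is then at most $e^{-b}$, and along a sequence $s\to\infty$ it tends to $e^{-b}$ at almost every $x$ near $x_0$. Indeed, by (\ref{eq-opp}) the measures $dx\,d\kappa_{s,x}$ converge to the law of a solution and its opposite. As the marginals are fixed, the convergence holds on products of Borel sets.

Multiply the restricted measure by $s^{-r/2}e^{-(1+s)f_0}$ and dilate $\delta$ by $1+s$, obtaining $\tau_s$. Integrating in $y$ by Laplace's method gives $\int e^{-\delta\cdot z}d\tau_s\le C$ for all small $w$. Integrating this in $w$ gives $\int e^{c|\delta|}d\tau_s\le C$. We may thus pass to a limit $\tau$. For small $w$ and test functions $\psi$ supported near $0$,
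\[
\int\psi(y)e^{-b(y,w)}dy=c_r\int\psi(u)\,(\det f_{yy})^{-1/2}(u,w)\,e^{-\delta\cdot z(w,u,0)}d\tau(u,\delta).
\]
Let $\psi$ concentrate at $0$. We find that $e^{-b^+}(\det h^-)^{1/2}$, as a function on $Z$, is the Laplace transform in $z$ of a positive measure.

The same holds for $e^{-b^-}(\det h^+)^{1/2}$. The variables in the two cases are affinely related, because $d_\theta b^++d_\eta b^-$ restricts, on the manifold of opposite pairs, to the differential of the critical value. Since $b^++b^-$ is constant on $Z$, (\ref{eq-dets}) shows that the polynomial $\pm\det\omega$ is the Laplace transform of a positive measure on an open set. It is then bounded in the imaginary directions, so it is constant.
\end{proof}

\begin{proposition}\label{prop-model}
At a typical point there are a connected adjoint semisimple group $G$ and opposite parabolic subgroups $Q^\pm$, containing no simple factor, with the following property. The germs $L^\pm$ are analytically identified with germs of $F^\pm=G/Q^\pm$, the set $I$ is open, and $\varpi$ is a $G$-invariant density on the set of opposite pairs. The infinitesimal symmetries of the structure form the Lie algebra of $G$.
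\end{proposition}

\begin{proof}
Let $\g$ be the Lie algebra of pairs of formal vector fields on $L^+$ and $L^-$ which are tangent to $I$ and multiply $\varpi$ by a constant. This constant is a character $\epsilon$ of $\g$. Let $\p^\pm$ be the stabilizers of the base points of $L^\pm$, and $\h=\p^+\cap\p^-$.

\begin{claim}
$\g$ is transitive on $I$ and finite dimensional. Some $H_1\in\h$ has eigenvalues with positive real parts on $\p^+/\h$, negative real parts on $\p^-/\h$, and zero real parts on $\g/(\p^++\p^-)$.
\end{claim}

\begin{proof}
In coordinates, the $k$-jet of the structure is an analytic map $s_k$ from $\Sigma$ to an algebraic variety, on which the jets of coordinate changes act algebraically. Consider the Zariski closure of the union of the orbits met by $s_k$. Only countably many such varieties occur, and the variety is constant along the flow. By Rosenlicht's theorem \cite{R}, finitely many invariant rational functions $J$ separate its generic orbits.

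Each $d(J\circ s_k)$ is a flow invariant covector on $\Sigma$ which vanishes on $\ker S$. By Lemma \ref{lem-S} the exponents on $T\cF^+/\ker S$ are negative and those on $T\cF^-/\ker S$ are positive. So $J\circ s_k$ is constant along $\cF^\pm$, hence on plaques. The derivative of $s_k$ along the plaque is therefore tangent to the orbit. This says that each tangent vector of $I$ is the value of a pair of vector fields preserving the structure to order $k$. The solutions form a decreasing sequence of nonempty affine spaces, whose images in each finite jet space stabilize. Hence there is a formal solution, and $\g$ is transitive.

In the same way, for large $k$ the image of $\h$ in $\mathfrak{gl}(TI)$ is the Lie algebra of the image of the stabilizer of $s_k(q)$. In suitable measurable frames the cocycle takes values in this group, which has finite index in a real algebraic group. At recurrent times $t_j$, take the logarithm of the hyperbolic part of the cocycle, divide it by $t_j$, and conjugate it into a fixed maximal split torus. By Lemma \ref{lem-S} a limit is, up to sign, the required $H_1$.

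Finally let $\hat I\cong I\times\mathbb R$ be the manifold of pairs of positive densities $(a^+,a^-)$ over $I$ with $a^+a^-=\varpi$. The algebra $\g\oplus\mathbb R$ is transitive on it. It preserves the two integrable distributions along which $a^+$, respectively $a^-$, is fixed. The normalized covectors annihilating their sum form the space $\cA$, and the corresponding Levi forms are $\pm\omega$. By Lemma \ref{lem-det} none of these vanishes, so the sum is bracket generating.

We pass to the graded algebra of the filtration defined by this distribution. By Tanaka's criterion \cite[Theorem 11.1, Corollary 2]{T}, it is finite dimensional provided that the elements of degree zero which act trivially in degrees $\le-2$ form a linear Lie algebra of finite type. These elements preserve $E^+$, $E^-$ and $\omega$, so they lie in $\mathfrak{so}(r,r)$, whose first prolongation is zero.
\end{proof}

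Let $\hat\h$ be the algebraic hull of $\ad\h$, and let $\fa\subset\hat\h$ be a maximal split torus containing the hyperbolic part of $\ad H_1$. Averaging over the Weyl group of $\hat\h$ gives a derivation $H\in\fa$ with the same signs which centralizes a Levi subalgebra of $\hat\h$. Subscripts $+,0,-$ will refer to the sign of the eigenvalues of $H$. Thus $\g_\pm\subset\p^\pm$ and $\p^\pm_0=\h_0$.

Let $\delta^\pm=-\tr(\ad|_{\g/\p^\pm})$ be the divergence characters of $\p^\pm$. Evaluating covectors on $\g$ identifies $\cA$ with the set of $\mu\in\g^*$ which equal $\delta^+$ on $\p^+$ and $\epsilon-\delta^-$ on $\p^-$. Lemma \ref{lem-det} becomes:
\begin{equation}\label{eq-star}
\text{the determinant of }\mu([\cdot,\cdot])\text{ on }\p^+/\h\times\p^-/\h\text{ is a nonzero constant on }\cA.
\end{equation}

\begin{claim}
The ideal $\s$ generated by $\g_\pm$ is semisimple, and $\s+\h=\g$.
\end{claim}

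\begin{proof}
By bracket generation, $\p^+$ and $\p^-$ generate $\g$, so $\s+\h=\g$. The ideal $\n=[\g,\mathrm{rad}\,\g]$ acts nilpotently, so $\delta^+$ vanishes on $\n\cap\h$. All $\mu\in\cA$ vanish on $\g_\pm$. Hence some $\mu\in\cA$ vanishes on $\n$. By (\ref{eq-star}), $\n\cap\p^+=\n\cap\h=\n\cap\p^-$. This space is normalized by both $\p^\pm$, so it is an ideal contained in $\h$, and it is zero. Thus $\n_\pm=0$. As $H$ maps the radical into $\n$, the radical lies in $\g_0$ and commutes with $\g_\pm$. So $\s$ is reductive with center in $\g_0$. Its generators then lie in $[\s,\s]$, and $\s$ is semisimple.
\end{proof}

For the moment replace $\h$ and $\p^\pm$ by their intersections with $\s$, and $\hat\h,\fa,H$ by their images in $\mathrm{Der}\,\s=\s$. Then $\epsilon=0$ and (\ref{eq-star}) still holds. Identify $\s^*$ with $\s$ by the Killing form.

Let $a\in\fa$ be dual to $\delta^+|_{\fa}$. The two forms agree on all of $\hat\h$, since both vanish on its nonzero $\fa$-weight spaces and on the elliptic and nilpotent elements centralizing $\fa$. So $a\in\cA$, and (\ref{eq-star}) shows that $\h_\pm$ is the kernel of $\ad a$ on $\s_\pm$. As $a$ is semisimple, the Killing form pairs $\h_+$ and $\h_-$ perfectly. But both lie in the unipotent radical of $\hat\h$, where the Killing form vanishes. Hence $\h_\pm=0$.

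Let $\z$ be the orthogonal space of $\h$ in $\s_0$. The relation $\delta^++\delta^-=0$ on $\h$ now says that $\h$ acts on $\z$ with trace zero. It follows that $\cA=c+\z$, where $c$ is the central element of $\s_0$ dual to $\tr(\ad|_{\s_+})$. By (\ref{eq-star}), $\det(\ad(c+z)|_{\s_+})$ is a nonzero constant for $z\in\z$. Since $c$ and $z$ commute, $\ad z$ is nilpotent on $\s_+$, by duality on $\s_-$, and hence on $\s$. The Killing form therefore vanishes on $\z$, so $\z$ is an ideal of $\h$ consisting of nilpotent elements.

By the theorem of Borel and Tits \cite{BT}, $\h$ lies in a parabolic subalgebra of $\s_0$ whose nilradical contains $\z$. Taking orthogonal spaces shows that $\h$ is this parabolic and $\z$ is its nilradical. The trace condition forces $\z=0$.

Thus $\h=\s_0$, the $\p^\pm$ are opposite parabolics, and $I$ is open. The centralizer of $\s$ in $\g$ is an ideal of weight zero, so it lies in the isotropy algebra and vanishes. Hence $\g=\s$. Finally, $\g$ preserves the nondegenerate analytic metric $\partial_\theta\partial_\eta\log\varpi$, and formal Killing fields of such a metric converge \cite{N}.
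\end{proof}

\subsection{The flag manifold}

We denote points of $F^\pm$ by $u^\pm$, or by $u$. A cell is the set of all points opposite to a given one.

\begin{proposition}\label{prop-global}
For typical $q$, the densities $K^\pm$ extend analytically to $M\times F^\pm$. After multiplication by constants they are probability densities. The maps $j^\pm:F^\pm\to\cH$, $j^\pm(u)=\log\big(K^\pm(o,u)/K^\pm(\cdot,u)\big)$, take $K^\pm(x,\cdot)$ to $\nu_x$.
\end{proposition}

\begin{proof}
In exponential coordinates on the cell opposite to $u^-$, the germ $K^+$ is defined on a ball whose radius is measurable in $q$. The flow acts linearly in these coordinates, with positive exponents. Going backward to recurrent times, we see that $K^+$ extends to the whole cell. The same holds for $K^-$.

For any invariant conull set, almost every nearby point on the leaves of $\cF^\pm$ through a typical point belongs to that set. Apply this at the recurrent times and take a countable intersection. We obtain a conull set of good points with the following property. If we fix one of $u^\pm$, move the other to almost any point of its cell, and continue its germ $K^\pm$ there, then the resulting data again come from a good point.

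So a good germ of $K^+$ extends to almost every cell containing its base point, and the extension is good almost everywhere. Every point of $F^+$ has a neighborhood contained in an open set of cells. Hence $K^+$ can be continued along all paths, and so can $K^-$.

Let $K^+_z$ be the continuation along $z\in\pi_1(F^+,u^+)$. The automorphisms of the model have finite orbits on this group. Summing $\log(K^+_z/K^+)(x,u^+)$ over such an orbit gives a measurable function of $q\in\Omega$. Each term is nonincreasing along the flow, since $\log K^+$ increases at the maximal rate $1$. By recurrence each term is constant, so $\nabla_x\log(K_z^+/K^+)=0$ almost everywhere, and hence identically. The sum of the squares of the differentials of these terms in $u^+$ is an invariant quadratic form on $E^+$, so it vanishes too. Thus $K^\pm$ are single valued up to constant factors.

Now $\sigma_xu$ is characterized by $d_u\log\big(\varpi(\cdot,\sigma_xu)/K^+(x,\cdot)\big)=0$. This equation has a unique solution, analytic in $(x,u)\in M\times F^+$, because the unipotent radical of $Q^+$ acts simply transitively on $c+\s_+$. The identities (\ref{eq-sigma}), (\ref{eq-meas}) and (\ref{eq-varpi}) persist by analyticity. The last two express $(K^+)^2$ through $\varpi$ and $\sigma_x$, so $K^+$ is single valued. The same is true of $K^-$.

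By (\ref{eq-meas}), $\sigma_x$ is a covering, of some degree $d$. The total masses $w^\pm(x)$ of $K^\pm(x,\cdot)$ satisfy $w^+=dw^-$, while (\ref{eq-sigma}) gives $\nabla w^+=-d\,\nabla w^-$. They are therefore constant, and Lemma \ref{lem-bdry}(a) completes the proof.
\end{proof}

Fix one such model, with $K^\pm$ normalized. Let $\tilde\Gamma$ be the group of pairs $(\gamma,g)\in\Gamma\times\mathrm{Aut}\,\g$ such that $g$ preserves $F^\pm$ and $g_*K^\pm(x,\cdot)=K^\pm(\gamma x,\cdot)$ for all $x$.

\begin{lemma}\label{lem-action}
$\tilde\Gamma$ maps onto $\Gamma$ and acts minimally on $F^\pm$. For every $u\in F^\pm$ and almost every $x$, the map $\nabla_x\log K^\pm(x,\cdot)$ is an immersion at $u$. Equivalently, for $u\in F^+$, the map $x\mapsto\sigma_xu$ is a submersion almost everywhere.
\end{lemma}

\begin{proof}
The map $(x,u)\mapsto\nabla_x\log K^+(x,u)$ is an immersion almost everywhere, and it takes $K^+dx$ to the law of $-\nabla b(x)$. Hence $j^+$ takes null sets to null sets. For the same reason the local images of this map are the hulls, and the structure at a typical $(x,j^+(u))$ is that of the model at $(u,\sigma_xu)$.

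Given $\gamma$, for almost every $u$ there is a typical $u'$ with $j^+(u')=\gamma j^+(u)$. The isomorphism of structures induces an automorphism $g$ of $\g$ with $gu=u'$, and $(\gamma,g)\in\tilde\Gamma$ by analyticity. Taking $\gamma=1$ shows that typical points with the same image under $j^+$ lie in one orbit. Minimality now follows from Lemma \ref{lem-bdry}(c). The points $u$ where the immersion property fails for all $x$ form a proper closed invariant set, which must be empty. The same arguments apply to $F^-$.
\end{proof}

\begin{lemma}\label{lem-min}
The parabolic subgroups $Q^\pm$ are minimal.
\end{lemma}

\begin{proof}
Suppose not. As $Q^+$ contains no simple factor, some simple root $\alpha$ outside its Levi factor is adjacent to a simple root of the Levi factor. Let $Y\subset F^+$ be the orbit of the base point $u_0$ under the rank one subgroup of $\alpha$. It is a sphere. The density bundle of $F^+$ restricts equivariantly to the power $\kappa$ of that of $Y$, where
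\[
\kappa=\frac{\langle\rho-\rho_L,\alpha\rangle}{\langle\rho,\alpha\rangle}>1.
\]
Here $\rho$ and $\rho_L$ are the half sums of the positive roots of $G$ and of the Levi factor.

Let $\vartheta$ be a density on $Y\setminus\{u_0\}$ invariant under the unipotent radical fixing $u_0$, and put
\[
w(x)=\int_YK^+(x,\cdot)^{1/2}\,\vartheta^{\,1-\kappa/2}.
\]
Near $u_0$ we have $\vartheta\asymp|u|^{-2d}$, where $|u|$ is a homogeneous gauge and $d$ is the homogeneous dimension. The integral converges because $d(\kappa-2)>-d$. We have $\Delta w=-w/4$, and $2\nabla\log w$ is an average of the unit vectors $\nabla\log K^+(x,u)$, $u\in Y$. By Lemma \ref{lem-action}, $|\nabla\log w|<1/2$ almost everywhere.

The images of $(Y,u_0)$ under the automorphisms of the model form a compact family. By equivariance, the integral of $1/4-|\nabla\log w|^2$ over any unit ball is therefore at least some $c>0$. Since $\chi_t$ varies by a bounded factor on unit balls, $\int\chi_t^2|\nabla\log w|^2\le1/4-c'$. This contradicts (\ref{eq-ground}).
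\end{proof}

\subsection{The map to the symmetric space}

Let $X$ be the symmetric space of $G$ with its Killing metric, and $F=F^\pm$ its full flag manifold. For $y\in X$ let $K_0(y,\cdot)$ be the Poisson kernel, that is, the probability density on $F$ invariant under the stabilizer of $y$. Let $\iota_y$ be the action on $F$ of the symmetry at $y$. We recall two standard facts. First, $U_0(u)=-\Hess_y\log K_0(y,u)$ is nonnegative and $U_0(\iota_yu)=U_0(u)$. Second, $K_0(y,u)K_0(y,u')/\varpi(u,u')$ extends continuously by zero to all pairs, and as a function of $u'$ it has a unique, nondegenerate maximum at $\iota_yu$.

\begin{proposition}\label{prop-poisson}
There is an analytic map $\pi:M\to X$ with $K^-(x,\cdot)=K_0(\pi(x),\cdot)$.
\end{proposition}

\begin{proof}
For $s>0$, the functions $\int\varpi(\cdot,u')^{-s}K^+(x,\cdot)^{1+s}$ and $K^-(x,u')^{-s}$ both solve $\Delta w=s(1+s)w$ in $x$. Their ratio is continuous and $\tilde\Gamma$-invariant on $M\times F$. By the strong maximum principle and minimality it is constant. The corresponding ratio for $K_0$ is constant by $G$-invariance. Hence the measure
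\[
\varpi(u,u')^{-s}K^+(x,u)^{1+s}K_0(y,u')^{1+s}
\]
on $F\times F$ has marginals which are constant multiples of $(K^+)^{1+s}K_0^{-s}$ and of $K_0^{1+s}(K^-)^{-s}$. Let $\Psi(x,y)$ be its mass and $\mu^+,\mu^-$ its normalized marginals. Laplace's method in $u'$ gives, for smooth $f$,
\begin{equation}\label{eq-transfer}
\int f\,d\mu^-=\int f\circ\iota_y\,d\mu^++O(1/s).
\end{equation}

For $(\xi,\xi')\in T_xM\times T_yX$, let $\mathcal I^\pm$ be the variance under $\mu^\pm$ of the derivative of the logarithm of its density in this direction. Computing with each marginal,
\begin{align*}
\Hess\log\Psi&=\mathcal I^+-(1+s)\int U^+(\xi,\xi)\,d\mu^++s\int U_0(\xi',\xi')\,d\mu^+\\
&=\mathcal I^-+s\int U^-(\xi,\xi)\,d\mu^--(1+s)\int U_0(\xi',\xi')\,d\mu^-.
\end{align*}
We add the two lines. By (\ref{eq-transfer}) and the symmetry of $U_0$, the terms containing $U_0$ contribute at least $-C_0|\xi'|^2$, with $C_0$ independent of $s\ge1$. The terms containing $U^\pm$ have trace $-1$ in $\xi$.

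Let $y_0(x)$ minimize the proper, strictly convex function $y\mapsto\int K^+\log(K^+/K_0)$. This barycenter is analytic and equivariant. Let $y_s(x)$ minimize the strictly convex function
\[
y\mapsto\log\Psi(x,y)+(C_0+1)\,d(y,y_0(x))^2,
\]
and let $r_s(x)$ be the minimum. Up to an additive constant, $\log\Psi$ is at least $s\int K^+\log(K^+/K_0)$ by Jensen's inequality, and it is at most $Cs$ at $y_0(x)$. So $d(y_s,y_0)$ is bounded independently of $s$. On this region the Hessian of $d(y,y_0(x))^2$ is at least $|\xi'|^2-C|\xi|^2$. Summing over the directions $(e_i,dy_s(e_i))$, with $e_i$ orthonormal, we obtain
\[
\Delta r_s\ge\frac12\sum_i(\mathcal I^++\mathcal I^-)+|dy_s|^2-C.
\]
The function $r_s$ is $\Gamma$-invariant, so the integral of $\sum_i(\mathcal I^++\mathcal I^-)+|dy_s|^2$ over $M/\Gamma$ is bounded.

Along a sequence $s\to\infty$, therefore, $y_s$ converges almost everywhere to a map $y_\infty$, and the measures $dx\,d\mu^\pm_{x,y_s(x)}$ converge to measures $m^\pm$ on $M\times F$. The bound on $\mathcal I^\pm$ shows that $\nabla_xm^\pm$ has a locally $L^2$ density with respect to $m^\pm$. So the conditional measures of $m^\pm$ on the slices $M\times\{u\}$ are absolutely continuous.

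The measure $m^+$ is carried by the pairs for which $u$ maximizes $K^+(x,\cdot)/K_0(y_\infty(x),\cdot)$. At such a critical point $\sigma_xu=\iota_{y_\infty(x)}u$. By (\ref{eq-transfer}), $m^-$ is the image of $m^+$ under $(x,u)\mapsto(x,\sigma_xu)$. Lemma \ref{lem-action} shows that, over any ball of $M$, the marginal of $m^-$ on $F$ is absolutely continuous. Hence $m^-$ is absolutely continuous on $M\times F$.

But $m^-$ is carried by the pairs for which $u'$ minimizes the analytic function $K^-(x,\cdot)/K_0(y_\infty(x),\cdot)$. This function is therefore constant for a set of $x$ of positive measure. For these $x$ we have $K^-(x,\cdot)=K_0(\pi(x),\cdot)$, where $\pi(x)$ is the barycenter of $K^-(x,\cdot)$. By analyticity the identity holds for all $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Put $B_u=-\log K_0(\cdot,u)$ and $v_i=v(X_i)$. The function $B_u$ is a sum of functions on the factors, and the $i$-th summand has squared gradient and Laplacian equal to $v_i^2$. If $\pi$ is harmonic and satisfies (\ref{eq-dil}), then $e^{-B_u\circ\pi/2}$ is a positive solution of $\Delta w=-v(M)^2w/4$. This gives equality in (\ref{eq-brooks}).

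Conversely, assume equality and scale so that $v(M)=1$. By Proposition \ref{prop-poisson}, every $B_u\circ\pi$ solves (\ref{eq-b}). So the quadratic form of $A=d\pi\circ d\pi^*$ is constant on the regular isotropy orbit formed by the vectors $\nabla B_u$. Differentiating along the orbit, we see that $A\nabla B_u$ lies in the maximal abelian subspace containing $\nabla B_u$. Each maximal abelian subspace is spanned by points of the orbit, so it is preserved by $A$. Thus $[A\xi,\xi]=0$, and $[A\xi,\xi']=[\xi,A\xi']$ by polarization.

Distinct eigenspaces of $A$ therefore commute. Being also orthogonal, they are invariant under the isotropy algebra, so they are sums of irreducible factors. This proves (\ref{eq-dil}). The equation $\Delta(B_u\circ\pi)=1$ now says that the tension field is orthogonal to every $\nabla B_u$, so $\pi$ is harmonic. By Lemma \ref{lem-action} no $\alpha_i$ vanishes identically. Together with Lemma \ref{lem-bdry}(a) and Proposition \ref{prop-global}, this gives (b). Since $\pi(M)$ has interior, $\tilde\Gamma\to\Gamma$ is injective. We obtain a homomorphism of $\Gamma$ onto a group $\Lambda\subset\mathrm{Isom}(X)$ for which $\pi$ is equivariant.

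Next we show that $\pi(M)$ meets every horoball. Take its center $\tau$ in the closed chamber of some $u\in F$, and let $J$ be the set of factors in which $\tau$ has a nonzero component. Let $a(x)$ be the Iwasawa coordinate of $\pi(x)$, normalized by $K_0(\pi(x),u)=e^{2\rho(a(x))}$, and let $\rho_J$ be the part of $\rho$ belonging to $J$. Integrating the Poisson kernel over fibers of the projections to partial flag manifolds gives the positive harmonic functions
\[
w=e^{2\rho_J(a)},\qquad w_\alpha=we^{-c_\alpha\alpha(a)}.
\]
Here $\alpha$ runs over the simple roots of the factors in $J$, and $c_\alpha>0$.

The function $w$ is represented by a measure on a $\nu$-null set. By Lemma \ref{lem-bdry}(b) its Martin measure has a nonzero singular part. Hence $w-\varepsilon\sum w_\alpha$ is unbounded above for small $\varepsilon$. Along a sequence on which it tends to infinity, all these $\alpha(a)$ are bounded below and $\rho_J(a)\to\infty$. As $\tau$ is a combination of these roots with positive coefficients, $\langle\tau,a\rangle\to\infty$, as required.

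It follows that an orbit of $\Lambda$ meets every horoball. It is then coarsely dense, for otherwise larger and larger empty balls touching a fixed orbit point would converge to an empty horoball. Since $\Lambda$ is minimal on $F$, it normalizes no proper parabolic subalgebra, so its Zariski closure is reductive by \cite{BT}. By \cite{Mo} the identity component of this closure has a totally geodesic orbit. That orbit is coarsely dense, so it is $X$. Thus the Zariski closure contains $G$.

Finally, $\Gamma$ acts amenably on its Poisson boundary $F$, see \cite{K2, Z1}. So the kernel of $\Gamma\to\Lambda$ is amenable, and $\Lambda\cap G$ acts amenably on $F$ and hence on $G$. By a theorem of R.~Zimmer \cite{Z2}, the closure of a countable subgroup acting amenably on a connected Lie group has solvable identity component. Here this component is normal in $G$ by Zariski density, so it is trivial. Therefore $\Lambda$ is discrete and cocompact, which proves (a).
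\end{proof}

\section{Applications to aspherical manifolds and\newline the Poisson equation}\label{sect-appl}

We first show that under the hypotheses of Theorem \ref{thm-asph} the map $\pi$ has no fibers and constant dilations.

\begin{proof}[Proof of Theorem \ref{thm-asph}]
Symmetric spaces satisfy the equality. Conversely, assume that it holds. Since $\Gamma$ is not amenable, $v(M)>0$ and Theorem \ref{thm-main} applies, with trivial kernel. The group $\Gamma$ is torsion free, so $\pi$ descends to a homotopy equivalence of closed manifolds. Hence $\dim M=\dim X$, and $\pi$ is proper of degree $\pm1$. If $X$ is irreducible, $\pi$ is a local homothety and we are done.

In general, the critical set of $\pi$ is the union of the sets where the differential of some component $\pi_i$ vanishes. These are analytic sets of codimension at least two, by uniqueness in the Cauchy problem for harmonic maps. So the Jacobian of $\pi$ does not change sign, and $\pi$ is injective almost everywhere.

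Let $w_i=\pi_*(\alpha_i\,dx)$. For $f_1,f_2\in C_c^\infty(X)$, Green's formula on $M$ gives $\sum_i\int\mathrm{div}_i(f_1\nabla_if_2)\,dw_i=0$. Every compactly supported vector field is a finite sum of fields $f_1\nabla f_2$. So $w_i$ is the product of the volume of $X_i$ with a measure on the other factors. As $\Gamma$ is not virtually a product, the lattice is irreducible, and its projection to the other factors is dense in the identity component. Therefore $w_i$ is a constant multiple of the volume of $X$.

The density of $w_i$ is $\alpha_i/|\mathrm{Jac}\,\pi|$, so the ratios of the $\alpha_i$ are constant. By (\ref{eq-dil}) the $\alpha_i$ are positive constants. After scaling the factors, $\pi$ is a local isometry between complete simply connected manifolds, hence an isometry.
\end{proof}

It remains to compare (\ref{eq-brooks}) with the other inequalities.

\begin{proof}[Proof of Theorem \ref{thm-gap}]
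A cocompact lattice in $\mathrm{Isom}(X)$ has trivial amenable radical. So the kernel in Theorem \ref{thm-main}(a) is the amenable radical of $\Gamma$, and the hypothesis gives $4\lambda_1(M)<v^2$. Cheeger's inequality then gives $\mathrm{Ch}<v$. If $\Delta u=1$, the divergence theorem yields $\mathrm{Ch}\ge1/\sup|\nabla u|$, so $\sup|\nabla u|>1/v$.

By \cite{L2} we have $\ell^2\le\beta\le\ell v$, so each of the equalities $\ell=v$ and $\beta=v^2$ implies the other. In that case section 3 of \cite{L2} provides a measure on $1$-Lipschitz horofunctions $b$ for which $e^{-vb}$ is harmonic and $|\nabla b|^2$ has mean one. Almost every such $b$ satisfies $|\nabla b|=1$ and $\Delta b=v$. Then $u=b/v$ contradicts the gradient bound just proved.
\end{proof}

Cocompact lattices are one ended and residually finite. Theorem \ref{thm-gap} therefore applies, for example, to every analytic metric when $\Gamma$ has infinitely many ends, or has exponential growth and no nontrivial finite quotient.

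\end{document}
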